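\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\Q}{\mathsf Q}
\newcommand{\ep}{\epsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{Slow mixing of edge flips via Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the relaxation time of edge flips from below by using the conformal
structure of Liouville quantum gravity (LQG) as a test function.
\begin{itemize}
\item For triangulations of a convex $n$-gon, the relaxation time is at least
$n^{(\sqrt{17}-1)/2-o(1)}$. The exponent is $1.561\ldots$, so this disproves
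Aldous's conjecture that the relaxation time has order $n^{3/2}$.
\item For quadrangulations of the sphere with $n$ faces, the relaxation time is at
least $n^{3/2-o(1)}$. The previously known exponent is $5/4$. This second result
takes as an input the recently announced convergence of uniformized random maps to
$\sqrt{8/3}$-LQG.
\end{itemize}
For the first result we mate the dual tree of the triangulation with an independent
continuum random tree, in such a way that every flip is a local modification of a
$\sqrt2$-LQG surface.
\end{abstract}

\section{Introduction}

\subsection{Overview}

An \emph{edge flip} deletes an edge of a planar map and puts it back in another
position inside the resulting face. Repeated random flips are the standard way to
simulate two-dimensional quantum gravity, and it is a long-standing problem to
determine how many flips are needed. We measure this by the \emph{relaxation time},
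the inverse of the spectral gap. If $(\mathsf M,\mathsf M')$ are two consecutive
states of a stationary reversible chain, then
\begin{equation}\label{eq:rel}
t_{\rm rel}=\sup_F\frac{2\Var F(\mathsf M)}{\E[(F(\mathsf M)-F(\mathsf M'))^2]}.
\end{equation}
Up to a constant, $t_{\rm rel}$ is a lower bound for the mixing time of the lazy
chain. We consider two chains.
\medskip

\noindent\textbf{Flips in a polygon.} The state is a triangulation of a convex
$n$-gon, and each step flips a uniformly chosen diagonal. This is the random walk on
the associahedron, or equivalently the rotation walk on binary trees. Aldous
conjectured that $t_{\rm rel}$ has order $n^{3/2}$ \cite{Ald}. Molloy, Reed and
Steiger \cite{MRS} proved a lower bound of this order, and polynomial upper bounds
appear in \cite{MRS,MT,EF}.
\medskip

\noindent\textbf{Flips on the sphere.} The state is a rooted quadrangulation with $n$
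faces. Each step chooses a uniform edge and, with equal probabilities, rotates it
clockwise, rotates it counterclockwise, or leaves it in place. Caraceni and Stauffer
\cite{CS} showed that $t_{\rm rel}$ lies between $n^{5/4}$ and $n^{11/2}$, up to
constants. Budzinski \cite{Bud} had obtained the lower bound $n^{5/4}$ for the mixing
time in the case of triangulations.
\medskip

We know of no earlier lower bound with a larger exponent for either chain. Both
exponents are those given by \emph{metric} observables, namely distances in the dual
tree and in the map.

Gwynne, Holden and Sun \cite{GHS21} distinguish three senses in which random maps
approximate LQG: the metric sense, the peanosphere (mating-of-trees) sense, and the
sense of conformal embeddings. They prove the first two jointly for uniform
triangulations. The third has been established in a number of settings
\cite{GMS,HS,Hol,HY,OAI}. We show that the last two points of view give new
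information about the dynamics of the map: \emph{conformal} observables relax more
slowly than metric ones, by a power of $n$.

\subsection{Main results}

\begin{thm}\label{thm:polygon}
Let $\Delta=(\sqrt{17}-1)/2$. For each $\ep>0$ and all large $n$, the flip chain on
triangulations of a convex $n$-gon satisfies $t_{\rm rel}\ge n^{\Delta-\ep}$.
\end{thm}

The proof of Theorem~\ref{thm:polygon} uses only published results. Our second
theorem uses the convergence of uniform maps to $\sqrt{8/3}$-LQG under
uniformization. This is the case $q=1$ of the theorem on Fortuin--Kasteleyn maps
announced in the preprint \cite{OAI}. We have not verified that preprint, so we
record the precise form we need as a hypothesis, (E) in Section~\ref{sec:E}.

\begin{thm}\label{thm:sphere}
Assume {\rm(E)}. For each $\ep>0$ and all large $n$, the flip chain on
quadrangulations with $n$ faces satisfies $t_{\rm rel}\ge n^{3/2-\ep}$.
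\end{thm}

We do not claim that either exponent is sharp. They have a common origin. If a
Riemann surface is modified in any way inside a set of diameter $\delta$, then
macroscopic cross-ratios change by only $O(\delta^2)$. For a function of
cross-ratios, the denominator in \eqref{eq:rel} is therefore controlled by the fourth
moment of the Euclidean diameter of a typical face. The KPZ relation \cite{DS}
predicts that this moment is $n^{-p+o(1)}$, where
\[
\tfrac{\gamma^2}4p^2+\big(1-\tfrac{\gamma^2}4\big)p=2 .
\]
This gives $p=\Delta$ for $\gamma=\sqrt2$, and $p=3/2$ for $\gamma=\sqrt{8/3}$.

A triangulated polygon is close to a tree, so for Theorem~\ref{thm:polygon} we must
first create a surface. We do so by mating the tree with an independent one, using
\cite{DMS}. Two requirements then compete. The surface must have the law of LQG up to
a superpolynomially small error, and a flip must change it only locally. Strong
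approximation, as used in \cite{GHS20}, is not local. The usual embedding of the tree
in a Brownian excursion is not local either, since a flip shifts the clock of one tree
against the other along a macroscopic arc. We remove this shift by means of a
Brownian stopping time which is almost independent of the stopped position.

\subsection*{Outline}

Section~\ref{sec:prelim} contains the distortion bound for cross-ratios, background
on LQG, and two estimates for quantum cones. We prove Theorem~\ref{thm:polygon} in
Section~\ref{sec:polygon} and Theorem~\ref{thm:sphere} in Section~\ref{sec:sphere}.
These two sections can be read independently.

\subsubsection*{Basic notation}

The constants $c,C>0$ may change from line to line and do not depend on $n$. A
quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. We write $B_r$ for
the open Euclidean disk of radius $r$ about $0$. A round annulus with radii $r<r'$
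has modulus $(2\pi)^{-1}\log(r'/r)$.

\section{Continuum preliminaries}\label{sec:prelim}

\subsection{Local surgery and cross-ratios}

Let $\chi(z_1,\dots,z_4)=\frac{(z_1-z_3)(z_2-z_4)}{(z_2-z_3)(z_1-z_4)}$.

\begin{lem}\label{lem:surgery}
Let $\Phi$ be an injective conformal map from $V=\{|z|>\delta\}\cup\{\infty\}$ into
the Riemann sphere, and let $a(z)=\min(1,\delta/|z|)$. Let $(z_i)$ and $(z_i')$ be
quadruples of distinct points with cross-ratios $\chi$ and $\chi'$. Suppose
$z_i'=\Phi(z_i)$ if $z_i\in V$, and $z'_i\notin\Phi(V)$ otherwise. Then for each
bounded Lipschitz $\psi:\R\to\R$,
\[
|\psi(\log|\chi'|)-\psi(\log|\chi|)|\le C_\psi\sum_{i<j}a(z_i)a(z_j).
\]
\end{lem}

\begin{proof}
After scaling and composing with a M\"obius map, we may assume that $\delta=1$ and
$\Phi(z)=z+\sum_{m\ge1}b_mz^{-m}$. The area theorem gives $|b_m|\le1$. If two of the
$z_i$ lie in $B_{100}$, the bound holds because $\psi$ is bounded.

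Otherwise, consider a pair of finite points with $|z_i|\le|z_j|$, so that
$|z_j|\ge100$. If $|z_i|>10$, the power series gives
\[
\Big|\log\Big|\frac{z_i'-z_j'}{z_i-z_j}\Big|\Big|\le Ca(z_i)a(z_j).
\]
If $|z_i|\le10$, then $|z_i'|\le11$ and $a(z_i)\ge1/10$, so the same bound holds. Now
sum over the factors of $\chi$, omitting those which contain $\infty$.
\end{proof}

\subsection{Background on quantum cones and mating of trees}\label{sec:background}

Let $\gamma\in\{\sqrt2,\sqrt{8/3}\}$, $Q=2/\gamma+\gamma/2$ and $\beta=Q-\gamma>0$.
Let $(\C,h,0,\infty)$ be a $\gamma$-quantum cone \cite[Section 4]{DMS}, with area
measure $\mu$. Its law as a surface is invariant under adding a constant to $h$.

In the coordinates $z=e^{u+i\vartheta}$, write
$h+Q\log|z|=X_u+h^\dagger(u,\vartheta)$, where $X$ is the circle average. For any
level $\ell$ we can scale the embedding so that $X$ first hits $\ell$ at $u=0$. We
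call this the \emph{embedding at level $\ell$}. Then $(X_u-\ell)_{u\ge0}$ is a
Brownian motion with drift $\beta$, and $(\ell-X_{-u})_{u\ge0}$ is an independent such
motion conditioned to stay positive. The field $h^\dagger$ is the lateral part of a
whole-plane Gaussian free field. It is independent of $X$ and stationary in $u$.

We have $\mu=e^{\gamma X}\mu^\dagger$, where $\mu^\dagger$ is determined by
$h^\dagger$. The $\mu^\dagger$-mass of $\{0\le u\le1\}$ has moments of all orders
$p<4/\gamma^2$. For each $q>0$, the $\mu^\dagger$-mass of a ball of radius $x\le1$ has
$(-q)$th moment at most $C_qx^{-C_q}$. See \cite{RV} for both facts.

Now let $\gamma=\sqrt2$. Let $\eta$ be an independent whole-plane space-filling
SLE$_8$, parametrized by $\mu$-mass with $\eta(0)=0$. For a function $Z$ on $\R$,
write $s\sim_Zs'$ if $Z_s=Z_{s'}$ and $Z\ge Z_s$ between $s$ and $s'$. We use the
following facts from \cite[Theorems 1.9 and 1.11]{DMS}; see also
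\cite[Section 4]{GHS23}.
\begin{enumerate}[label=(M\arabic*)]
\item Suitably normalized, the left and right boundary length processes $L,R$ of
$\eta$ are independent standard two-sided Brownian motions. They determine $(h,\eta)$
up to rotation and scaling. Shifting time corresponds to recentering the surface, and
Brownian scaling corresponds to adding a constant to $h$.
\item We have $\eta(s)=\eta(s')$ if and only if $s$ and $s'$ are equivalent under the
relation generated by $\sim_L$ and $\sim_R$.
\item For a fixed interval or half-line $I$, the increments of $(L,R)$ on $I$ a.s.\
determine the quantum surface $\eta(I)$ decorated by the curve $\eta|_I$.
\item For fixed $s$, the boundary of $\eta((-\infty,s])$ consists of two whole-plane
SLE$_2$ curves started from $\eta(s)$.
\end{enumerate}
Away from its starting point, an SLE$_2$ curve is locally contained in the boundary of
a H\"older domain \cite{RS}. It therefore has zero area and is removable for
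continuous $W^{1,2}$ functions \cite{JS}. This property is local, as one sees by
multiplying by a cutoff function, so finitely many such curves can be removed one at a
time. Thus a continuous injection on an open set which is conformal off finitely many
of the curves in (M4) is conformal.

Finally, fix a compact set. By \cite[Proposition 3.4 and Remark 3.9]{GHM}, the
following fails with probability smaller than any power of $x$ as $x\to0$: every
segment of $\eta$ in this set with diameter at least $\sqrt x$ contains a ball of
radius $x$.

\subsection{Two estimates for quantum cones}

Let $\gamma=\sqrt2$ and define $\rho(s)$ by $\mu(B_{\rho(s)})=s$. For $l\in\{1,2\}$,
consider the connected sets which contain $0$ and are unions of at most $\log^7n$ sets
$\eta(I)$, with $I$ an interval of length at most $l$. Let $\delta_l$ be the supremum
of $|z|$ over all points of all such sets, and put
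\begin{equation}\label{eq:A}
A^{(l)}=\frac1n\int_0^n\min\big(1,\delta_l/\rho(s)\big)\,ds .
\end{equation}

\begin{lem}\label{lem:cone}
We have $\E[(A^{(2)})^4]\le n^{-\Delta+o(1)}$.
\end{lem}

\begin{proof}
Fix $\ep>0$ and $p\in(1,\Delta)$, and use the embedding at level $\ep\log n$.

We first show that $\P[\delta_2>e]\le n^{-2}$ for large $n$. If $\delta_2>e$, then the
annulus $\{1\le|z|\le e\}$ contains a segment of $\eta$ with diameter at least
$\log^{-7}n$ and mass at most $2$. Fix $\ep'>0$. Outside an event of negligible
probability, this segment contains one of $O(n^{2\ep'})$ fixed balls of radius
$n^{-\ep'}$. By the negative moment bound, the probability that one of these balls has
mass at most $2$ is $O(n^{-\gamma\ep q+(C_q+2)\ep'})$. It suffices to choose $q$ large
and then $\ep'$ small.

Since $\gamma\beta=1$ and $\gamma^2=2$, we have
$\E[e^{\gamma p(X_u-X_0)}]=e^{(p+p^2)u}$ for $u\ge0$. For $u<0$ this expectation
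decays exponentially in $|u|$. The same bounds hold, up to constants, for the maximum
of $X$ over $[u,u+1]$. Since $p<2=4/\gamma^2$, Minkowski's inequality over the annuli
$\{j\le u\le j+1\}$ gives
\[
\E[\mu(B_{e^{u+1}})^p]\le Cn^{\gamma\ep p}e^{(p+p^2)u},\qquad u\ge0 .
\]
We have $p+p^2<\Delta+\Delta^2=4$, so Markov's inequality yields
\[
\E[\min(1,e/\rho(s))^4]=\int_0^\infty4e^{-4u}\,\P[\rho(s)\le e^{u+1}]\,du
\le Cn^{\gamma\ep p}s^{-p}.
\]
By Minkowski's inequality in \eqref{eq:A},
$\E[(A^{(2)})^4]\le n^{-2}+Cn^{\gamma\ep p-p}$. Let $\ep\to0$ and $p\to\Delta$.
\end{proof}

Now let $\gamma=\sqrt{8/3}$ and let $D$ be the LQG metric of the cone \cite{GM}. Its
length element is $e^{\xi X}$ times that of a metric $D^\dagger$ determined by
$h^\dagger$, where $\xi=1/\sqrt6$. The $D^\dagger$-distance within a fixed connected
open set between two fixed disjoint non-trivial continua has moments of all positive
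and negative orders \cite[Proposition 3.1]{DFGPS}.

\begin{lem}\label{lem:metric}
For each $\ep>0$ and all large $y$, there are random radii $r_1,r_2$ with
$\E[\min(1,r_1/r_2)^4]\le y^{-6+\ep}$ such that the following holds with probability
at least $1-y^{-6}$. The closed $D$-ball of radius $1$ about $0$ lies in $B_{r_1}$,
and the $D$-ball of radius $y$ about $0$ contains a loop surrounding $B_{r_2}$.
\end{lem}

\begin{proof}
Let $\alpha>0$ be small and use the embedding at level
$\ell_1=\alpha\xi^{-1}\log y$. Let $\sigma$ be the first time $X$ hits
$\ell_2=(1-\alpha)\xi^{-1}\log y$. Set $r_1=e$ and $r_2=e^{\sigma-3}$. Since
$\sqrt{\beta^2+8}-\beta=\sqrt6$,
\[
\E[e^{-4\sigma}]=e^{-\sqrt6(\ell_2-\ell_1)}=y^{-6(1-2\alpha)} .
\]
The distance across $\{0\le u\le1\}$ is $y^\alpha$ times a random variable with all
negative moments. This gives the assertion about $r_1$.

For each integer $j\le\sigma-2$, choose a loop around $\{j\le u\le j+1\}$ and a path
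across $\{j\le u\le j+2\}$. We can do this so that their total $D^\dagger$-lengths
$Y_j$ are identically distributed, independent of $X$, and have all moments. The union
of these curves is connected and accumulates at $0$. Its $D$-length is at most
\[
y^{1-\alpha}\sum_{j\le\sigma-2}Y_j\exp\big(\xi(\max\nolimits_{[j,j+2]}X-\ell_2)\big).
\]
Read backward from $\sigma$, the process $\ell_2-X$ is a Brownian motion with positive
drift conditioned to stay positive. Hence every moment of the sum is bounded uniformly
in $y$. This gives the assertion about $r_2$.
\end{proof}

\section{Flips in a polygon}\label{sec:polygon}

In this section we prove Theorem~\ref{thm:polygon}. It is convenient to use the
$(n+1)$-gon. Its triangulations are dual to planted plane binary trees with $n$
leaves. The $n-2$ diagonals correspond to the internal edges of the tree, and a flip
is a rotation
\[
((\mathsf A,\mathsf B),\mathsf C)\longleftrightarrow(\mathsf A,(\mathsf B,\mathsf C))
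\]
at such an edge. Throughout the section $k=\lceil\log^2n\rceil$ and $w=\log^3n$.

\subsection{A stopping time almost independent of the position}

Brownian stopping times which are exactly independent of the stopped position are
studied in \cite{DRVY}. We need an approximate version in which the time has the law
${\rm Gamma}(k)$ of a sum of $k$ independent standard exponentials. The construction
resembles an intertwining in the sense of \cite{RP}.

\begin{lem}\label{lem:clock}
For all large $k$ there are a randomized stopping time $\tau\le2k$ for a standard
Brownian motion $R$, and a probability measure $\nu$ on $\R$, such that the law of
$(\tau,R_\tau)$ is within total variation distance $e^{-ck}$ of
${\rm Gamma}(k)\otimes\nu$.
\end{lem}

\begin{proof}
Let $j_0=\lceil k/4\rceil$. For $j_0\le j\le k$, put
\[
\nu_j(y)=\frac1{2\pi}\int_{-\sqrt2}^{\sqrt2}(1-x^2/2)^je^{ixy}\,dx .
\]
Then $\int\nu_j=1$, $|\nu_j|\le1$ and $\frac12\nu_j''=\nu_{j+1}-\nu_j$. By Poisson's
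integral, $\nu_j(y)$ is a positive multiple of $|y|^{-j-1/2}J_{j+1/2}(\sqrt2|y|)$. The
first positive zero of the Bessel function $J_{j+1/2}$ exceeds $j$
\cite[Section 15.3]{Wat}. Hence $\nu_j>0$ on $H=[-k/8,k/8]$.

For $y>0$, shift the contour of integration up by $1/9$. On the horizontal part,
$|1-x^2/2|\le1+1/162$. At height $s$ on the vertical parts, $|1-x^2/2|\le2s$. Thus
\[
|\nu_j(y)|+|\nu_j'(y)|\le Ce^{k/162-y/9}+C\int_0^{1/9}(2s)^je^{-sy}\,ds .
\]
As $\nu_j$ is even, it follows that
\begin{equation}\label{eq:tails}
\int_{|y|\ge k/9}\big(|\nu_j|+|\nu'_j|\big)\le e^{-ck}.
\end{equation}

Let $\pi_j(s)=e^{-s}s^j/j!$, so that $\pi_{k-1}$ is the ${\rm Gamma}(k)$ density. Put
$g(s,y)=\sum_{j=j_0}^{k-1}\pi_j(s)\nu_j(y)$. Since $\pi_j'=\pi_{j-1}-\pi_j$,
\begin{equation}\label{eq:pde}
\partial_sg=\tfrac12\partial_y^2g-\pi_{k-1}\nu_k+\pi_{j_0-1}\nu_{j_0}.
\end{equation}
Let $s_0=k/2$. A Poisson variable of mean $s_0$ lies in $[j_0,k-1]$ with probability
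$1-O(e^{-ck})$. So the Fourier transform of $g(s_0,\cdot)$ is within $e^{-ck}$ of
$e^{-s_0x^2/2}$ in $L^1$. Hence $g(s_0,\cdot)$ is uniformly within $e^{-ck}$ of the
density of $R_{s_0}$.

After time $s_0$, kill $R$ at rate $\kappa=1_H\,\pi_{k-1}\nu_k/g$. This rate is
nonnegative and bounded, since $\kappa\le\nu_k/\nu_{k-1}$ on $H$. Let $\omega$ be a
smooth cutoff supported in $H$ and equal to $1$ on $[-k/9,k/9]$, with its first two
derivatives bounded uniformly in $k$. By \eqref{eq:pde},
\[
\partial_s(\omega g)=\tfrac12\partial_y^2(\omega g)-\kappa\,\omega g+\mathcal E,
\qquad
\mathcal E=\omega\pi_{j_0-1}\nu_{j_0}-\omega'\partial_yg-\tfrac12\omega''g .
\]
We have $\int_{s_0}^\infty\pi_{j_0-1}\le e^{-ck}$. Together with \eqref{eq:tails},
this bounds the $L^1$ norm of $\mathcal E$ on $[s_0,\infty)\times\R$ by $e^{-ck}$.

The density of the surviving particle solves the same equation with $\mathcal E=0$.
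By Duhamel's formula, the map from initial data and source to the distribution of the
killing time and position is a contraction in $L^1$. That distribution is therefore
within $e^{-ck}$ of
\[
\kappa\,\omega g=\pi_{k-1}(s)\,\omega(y)\nu_k(y),\qquad s\ge s_0 .
\]
This has mass $1+O(e^{-ck})$. Let $\tau$ be the minimum of the killing time and $2k$,
and let $\nu$ be the normalization of $\omega\nu_k$.
\end{proof}

Let $\mathcal K(s,y)$ be the conditional law of $R|_{[0,\tau]}$ given
$(\tau,R_\tau)=(s,y)$. We choose a version which, for every $(s,y)$, is carried by
paths of duration $s$ and increment $y$.

\subsection{From a triangulation to a quantum surface}\label{sec:kernel}

We recall the standard description of a marked Brownian excursion
\cite[Chapter III]{LG}, \cite[Chapter 7]{Pit}. Under It\^o's measure, mark the
excursion at the times of a Poisson process of rate $2$, and condition on having
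exactly $n$ marks $u_1<\dots<u_n$. The duration $t$ has density proportional to
$t^{n-3/2}e^{-2t}$. Given $t$, the path is a Brownian excursion and the marks are
independent uniform points.

The shape of the tree spanned by the marks is a uniform planted binary tree. Given
the shape, its edge lengths are i.i.d.\ exponential. The marks cut $[0,t]$ into $n+1$
\emph{gaps}. On each gap the path has a \emph{descent} from its initial value to its
minimum, and an \emph{ascent} from there to its final value. Both are sums of edge
lengths. Given the tree and its edge lengths, the increment paths on the gaps are
independent, and the law of each depends only on its descent and ascent.

Given a planted binary tree $\T$ with $n$ leaves, we construct a pair $(L,R)$ as
follows.
\begin{enumerate}[label=(\arabic*)]
\item Sample $t$, the marks and $L|_{[0,t]}$ from the above law conditioned on the
shape being $\T$. Extend $L$ to $\R$ by two independent Brownian motions.
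\item Declare $t$ to be a mark, and add an independent Poisson process of marks of
rate $2$ after $t$. Color $t$ blue. Color every other mark red or blue by independent
fair coins.
\item Cut $[0,\infty)$ into \emph{blocks} at every $k$th red mark, and keep the blocks
up to and including the one which contains $t$. Give these blocks i.i.d.\ increments
with law $\nu$, independent of everything so far. On a block of duration $s$ and
increment $y$, sample the increment path of $R$ from $\mathcal K(s,y)$. Extend $R$ to
$\R$ by two independent Brownian motions.
\end{enumerate}
The purpose of step (3) is that the increment of $R$ on a block does not depend on
the duration of the block. The purpose of the blue marks is to keep $t$ random when
$R$ is given.

Let $\P^t$ be the law under which $L$ is a Brownian excursion of duration $t$,
extended as in step (1), and $R$ is an independent two-sided Brownian motion. Call
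$t^{-1/2}(L_{t\,\cdot},R_{t\,\cdot})$ the \emph{rescaled pair}.

\begin{lem}\label{lem:law}
Let $\T$ be uniform.
\begin{enumerate}[label=(\roman*)]
\item Up to a measure of negligible mass, the law of $(t,L,R)$ is bounded by
\[
Cn^{-1/2}\,1\{|t-n/2|\le\sqrt n\log n\}\,dt\,\P^t .
\]
\item The expectation of each bounded measurable function of the rescaled pair
converges to its expectation under $\P^1$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the following reference model. Let $R$ be a Brownian motion, and cut it into
blocks by iterating Lemma~\ref{lem:clock}. Put a red mark at the end of each block and
$k-1$ independent uniform red marks inside it. Add an independent Poisson process of
blue marks of rate $1$. Let $t$ be the $(n+1)$th mark, and build $L$ by scaling an
independent normalized excursion to duration $t$.

In the first $n$ blocks, replace the law of the duration and increment by
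${\rm Gamma}(k)\otimes\nu$. This has negligible cost in total variation. The marks in
these blocks then form a Poisson process of rate $2$ with fair colors. If we now
condition on $t$ being blue and reweight by a constant times $t^{-3/2}$, we obtain the
construction above. The conditioning has probability $1/2$. The normalized weight is
bounded on $\{t\ge n/3\}$ and tends to $1$ in probability.

In the reference model, condition on $R$ and the red marks. For $t$ to be a blue mark
in $ds$, the number of blue marks before $s$ must take one prescribed value. So this
event has probability at most $Cs^{-1/2}ds$. In the construction, $t$ has a Gamma law
and $|t-n/2|>\sqrt n\log n$ has negligible probability. This proves (i).

The rescaled pair converges in law to $\P^1$ in the reference model, because
$t/n\to1/2$. The color of $t$ affects $R$ only from the start of the block containing
$t$. This block vanishes in the scaling limit, and $R$ is a Brownian motion after it.
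So the convergence in law also holds for the construction. For each fixed $x$, the
density bound shows that on $\{|t-n/2|\le x\sqrt n\}$ the law of the rescaled pair is
at most $Cx\,\P^1$, up to negligible mass. The probability of this event is close to
$1$ when $x$ is large. Approximating a measurable function by continuous ones in
$L^1(\P^1)$ gives (ii).
\end{proof}

We next compare $\P^t$ with the law $\P$ of two independent two-sided Brownian
motions. Under $\P$, for $a>0$, let $g_a<0<d_a$ be the hitting times of $-a$ by $L$
which are closest to $0$. Put $t=d_a-g_a$ and $u=-g_a$, and recenter the paths at time
$g_a$. Bismut's decomposition \cite[Chapter XII]{RY} states that under $\P\otimes da$
the resulting triple has distribution
\begin{equation}\label{eq:bismut}
c\,t^{-3/2}1\{0<u<t\}\,dt\,du\,\P^t .
\end{equation}
Thus, recentered at a uniform time of $[0,t]$, the pair $(L,R)$ from our construction
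is absolutely continuous with respect to $\P$, up to negligible mass. It therefore
encodes a surface and a curve $\eta$ as in Section~\ref{sec:background}, outside an
event of negligible probability.

Let $A_u$ be the quantity $A^{(1)}$ of \eqref{eq:A} for the surface recentered at
$\eta(u)$. We set it to $1$ if the surface is undefined.

\begin{lem}\label{lem:A}
If $\T$ is uniform, then $\E\big[\int_0^tA_u^4\,du\big]\le n^{1-\Delta+o(1)}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:law}(i), it suffices to prove the bound under $\P^t$, uniformly for
$t\in[n/3,n]$. Apply Brownian scaling to change the duration to any $t'\in[t,2t]$. The
integrand in \eqref{eq:A} is decreasing in $s$. So $A^{(1)}$ before scaling is at most
$A^{(2)}$ after scaling. Averaging over $t'$ and using \eqref{eq:bismut}, we get
\[
\E^t\Big[\int_0^tA_u^4\,du\Big]\le
C\sqrt n\;\E\Big[(A^{(2)})^4\,\big|\min\nolimits_{[0,2n]}L\big|\Big],
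\]
where the right side refers to $\P$. The contribution of
$|\min_{[0,2n]}L|>\sqrt n\log n$ is negligible. Now apply Lemma~\ref{lem:cone}.
\end{proof}

For $Z\in\{L,R\}$ and $b\in\R$, let
\[
S_Z(b)=\big\{s\in\R:\ Z_s=\min\nolimits_{[s\wedge b,\,s\vee b]}Z\ge Z_b-w\big\}.
\]
These times encode the segment of length $w$ which descends from $b$ in the tree coded
by $Z$. In particular $\eta(S_Z(b))$ is a path started from $\eta(b)$. Call a
configuration \emph{good} if the surface is defined, $n/3\le t\le n$, and the
following hold.
\begin{enumerate}[label=(G\arabic*)]
\item Every block has duration at most $2k$, and every unit interval in $[0,t]$
contains at most $k$ marks.
\item Both $L$ and $R$ oscillate by at most $w/20$ on every subinterval of $[-n,2n]$
of length $10k$.
\item For all $b\in[-n,2n]$ and $Z\in\{L,R\}$, the set $S_Z(b)$ meets at most $w^2$
intervals $[j,j+1]$ with $j\in\mathbb Z$.
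\end{enumerate}

\begin{lem}\label{lem:good}
If $\T$ is uniform, the probability that the configuration is not good is negligible.
\end{lem}

\begin{proof}
The condition on $t$ and (G1) follow from Gamma and Poisson tail bounds. For (G2) and
(G3), Lemma~\ref{lem:law}(i) and \eqref{eq:bismut} let us work with two-sided Brownian
motion on $[-3n,3n]$, at a polynomial cost. Then (G2) is a Gaussian tail bound.

For (G3), the oscillation bound reduces us to integer $b$, one direction of time, and
depth $2w$. Start at $b$, and repeatedly wait one unit of time and then wait for a new
running minimum. Conditionally on the past, each round lowers the minimum by at least
$1$ with probability at least $c$. So the probability that more than $w^2/20$ rounds
are needed to descend by $2w$ is at most $e^{-cw^2}$. Each round accounts for at most
two unit intervals. A union bound finishes the proof.
\end{proof}

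\subsection{A flip is a local surgery}

Let $\T'$ be obtained from $\T$ by a rotation at an internal edge. We couple the
constructions for $\T$ and $\T'$, and use primes for the latter.

Give corresponding edges the same length, and let $\lambda$ be the length of the
rotated edge. Suppose the rotation turns $((\mathsf A,\mathsf B),\mathsf C)$ into
$(\mathsf A,(\mathsf B,\mathsf C))$; the other direction is symmetric. Descents and
ascents change in exactly four gaps, the ones which border these three subtrees. From
left to right, the increments of $L$ on these gaps change by
$-\lambda,+\lambda,+\lambda,-\lambda$.

Sample the paths of $L$ and $L'$ on these four gaps independently. Use the same
increment paths on all other gaps. Use the same colors, the same spacings between marks
after the end of the excursion, the same Brownian extensions, and the same block
increments of $R$. At most four blocks contain a changed gap. Sample $R$ and $R'$
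independently on these blocks, and use the same increment paths on all other blocks.
Each of the two configurations has the law of Section~\ref{sec:kernel}.

Enlarge each changed block at both ends by independent uniform amounts in $[0,1]$, the
same in both configurations. Let $J$ and $J'$ be the unions of the enlarged blocks.
There is a natural increasing bijection $\theta:\R\setminus J\to\R\setminus J'$, which
is a translation on each component. By construction:
\begin{equation}\label{eq:same}
\begin{gathered}
R'\circ\theta=R\ \text{ on }\R\setminus J;\\
L'\circ\theta-L\ \text{ is constant on each component of $\R\setminus J$, and zero on
the unbounded ones.}
\end{gathered}
\end{equation}

\begin{prop}\label{prop:local}
Let $\T$ and the rotated edge be uniform. Outside an event of negligible probability,
there is a compact connected set $U\supset\eta(J)$ with the following properties.
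\begin{enumerate}[label=(\roman*)]
\item The set $U$ is covered by at most $17w^2$ sets $\eta([j,j+1])$.
\item There is an injective conformal map $\Phi:\C\setminus U\to\C$ fixing $\infty$
such that, for $s\notin J$ and $z\notin U$, we have $\eta(s)=z$ if and only if
$\eta'(\theta(s))=\Phi(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
The tree $\T'$ is also uniform, so we may assume that both configurations are good.
Let $S$ be the union of $J$ and the sets $S_L(b)$ and $S_R(b)$, where $b$ ranges over
the at most eight endpoints of $J$. Put $U=\eta(S)$. Then (i) follows from (G1) and
(G3).

Let $y$ be the height of the lower endpoint of the rotated edge. Each changed gap
contains a visit to an endpoint of that edge, and $\lambda\le w/20$ by (G2). The
subtrees $\mathsf A,\mathsf B,\mathsf C$ lie above height $y$. Hence, by (G2),
\begin{equation}\label{eq:hull}
|L-y|\le w/10\ \text{ on }J,\qquad L\ge y-w/10\ \text{ on the convex hull of }J.
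\end{equation}
The same holds for $L'$ and $J'$. By \eqref{eq:hull}, all the paths $\eta(S_L(b))$
pass through one common point, which has height $y-w/2$ in the tree coded by $L$.
Therefore $U$ is connected.

We claim that for $s\notin S$ and $Z\in\{L,R\}$, the $\sim_Z$-class of $s$ avoids $J$,
and $\theta$ maps it onto the $\sim_{Z'}$-class of $\theta(s)$. To see this, move from
$s$ in either direction until $Z$ first goes strictly below $Z_s$. If we do not meet
$J$, the two configurations have the same increments along the way. If we enter $J$ at
an endpoint $b$, then $Z_b>Z_s+w$, because $s\notin S_Z(b)$. There are two cases.
\begin{itemize}
\item If $Z=R$, then by (G2) both $R$ and $R'$ stay strictly above $R_s$ on this
component of $J$ and on its counterpart in $J'$. This applies to every component we
meet, so the claim follows from \eqref{eq:same}.
\item If $Z=L$, then $L_s<y-9w/10$. By \eqref{eq:hull}, $s$ lies outside the convex
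hull of $J$, and both $L$ and $L'$ stay strictly above $L_s$ on the respective convex
hulls. Outside these hulls the paths agree by \eqref{eq:same}, so the claim follows.
\end{itemize}

If $z\notin U$, then all times in $\eta^{-1}(z)$ lie outside $S$. By the claim and
(M2), $\theta(\eta^{-1}(z))$ is the full preimage under $\eta'$ of a single point,
which we call $\Phi(z)$. The map $\Phi$ is injective and has the property in (ii).
Since $\eta$ and $\eta'$ are continuous and proper, $\Phi$ is continuous and fixes
$\infty$.

It remains to show that $\Phi$ is conformal. Because of the random enlargements, the
endpoints of $J$ have a joint density given $(L,R)$, and likewise for $J'$ given
$(L',R')$. By Fubini's theorem, (M3) and (M4) apply to the components $I$ of
$\R\setminus J$ and to their images $\theta(I)$. By (M3) and \eqref{eq:same}, $\Phi$
is conformal on the part of $\C\setminus U$ in the interior of each $\eta(I)$. The rest
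of $\C\setminus U$ lies in finitely many of the curves in (M4), and these are
removable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:polygon}}

For $\mathbf s=(s_1,s_2,s_3)\in(0,1)^3$, let
\[
r(\mathbf s)=\frac{|\eta(ts_1)-\eta(ts_3)|}
{|\eta(ts_1)-\eta(ts_3)|+|\eta(ts_2)-\eta(ts_3)|}.
\]
This equals $\psi(\log|\chi|)$ with $z_i=\eta(ts_i)$, $z_4=\infty$ and
$\psi(x)=1/(1+e^{-x})$. For a box $\mathbf I=I_1\times I_2\times I_3\subset(0,1)^3$,
let $f$ be the average of $r$ over $\mathbf I$, with $f=0$ if the surface is
undefined. By (M1), $f$ is a function of the rescaled pair. Our test function is
\[
F(\T)=\E[f\mid\T].
\]

\begin{lem}\label{lem:var}
There is a box $\mathbf I$ for which $\liminf_{n\to\infty}\Var F(\T)>0$.
\end{lem}

\begin{proof}
We first work under $\P^1$. Let $\mathbf e=L|_{[0,1]}$,
$m(\mathbf s,\mathbf e)=\E^1[r(\mathbf s)\mid\mathbf e]$ and
$m(\mathbf s)=\E^1[r(\mathbf s)]$. A fixed time in $(0,1)$ is a.s.\ not a one-sided
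local minimum of $L$ or $R$. So by (M2), fixed distinct times have distinct images
under $\eta$. Hence $m(\cdot)$ is continuous and positive at triples of distinct
times.

Suppose that $\E^1[f\mid\mathbf e]$ is a.s.\ constant for every rational box. Then for
almost every $\mathbf e$ we have $m(\mathbf s,\mathbf e)=m(\mathbf s)$ for almost every
$\mathbf s$. Given such an $\mathbf e$, choose distinct $s_1,s_3\in(0,1)$ with
$s_1\sim_Ls_3$, so that $\eta(s_1)=\eta(s_3)$. Since $\mu$ has no atoms, we can choose
$s_2$ with $\eta(s_2)\ne\eta(s_3)$ conditionally a.s. By bounded convergence,
$m(\mathbf s',\mathbf e)\to0$ as $\mathbf s'\to\mathbf s$. This contradicts the
continuity and positivity of $m(\cdot)$.

Hence there are a box $\mathbf I$ and a bounded continuous function $G$ of finitely
many values of $\mathbf e$ such that ${\rm Cov}(f,G(\mathbf e))\ne0$ under $\P^1$. By
Lemma~\ref{lem:law}(ii), the corresponding covariance in our construction converges to
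this value.

The height $L_{u_i}$ is a sum of i.i.d.\ edge lengths, and the number of terms is the
depth of the $i$th leaf of $\T$. Moreover $t/n\to1/2$ and
$u_{\lfloor sn\rfloor}/t\to s$. By the law of large numbers, there are uniformly
bounded functions $G_n$ with $G_n(\T)-G(\mathbf e)\to0$ in probability, where now
$\mathbf e$ is the rescaled excursion. Thus
${\rm Cov}(F(\T),G_n(\T))={\rm Cov}(f,G_n(\T))$ has a nonzero limit, which proves the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
Fix $\mathbf I$ as in Lemma~\ref{lem:var}. Let $\T$ and the rotated edge be uniform.
Work on the event that both configurations are good and Proposition~\ref{prop:local}
holds.

The upper endpoint of the rotated edge is a branch point. It is visited at the minimum
of exactly one gap, which is one of the four changed gaps. Let $u_*$ be the mark at the
right end of that gap. Different internal edges give different marks $u_*$.

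Let $u\in[0,t]$ with $|u-u_*|\le1$, and recenter the surface at $\eta(u)$. Since
$17w^2+1\le\log^7n$ for large $n$, Proposition~\ref{prop:local}(i) gives
$U\subset\overline{B_{\delta_1}}$. Let $a(z)=\min(1,\delta_1/|z|)$. The curve $\eta$
pushes Lebesgue measure forward to $\mu$, the function $a$ is radially decreasing, and
$t\le n$. Therefore
\begin{equation}\label{eq:rearr}
\int_0^ta(\eta(v))\,dv\le nA_u .
\end{equation}

Let $v_i$ and $v'_i$ be uniform on $tI_i$ and $t'I_i$, independently for $i=1,2,3$.
The sets $J,J'$ have length $O(k)$, and $\theta$ moves points by $O(k)$. So we can
couple these times so that $v_i\notin J$ and $v_i'=\theta(v_i)$ for all $i$, except
with probability $O(k/n)$. Lemma~\ref{lem:surgery}, Proposition~\ref{prop:local}(ii)
and \eqref{eq:rearr} give
\[
|f-f'|\le CA_u^2+Ck/n .
\]
Square this bound and average it over $u$. Then average over the $n-2$ internal edges.
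By (G1), each $u$ is used for at most $2k$ edges. Jensen's inequality and
Lemma~\ref{lem:A} now give
\[
\E[(F(\T)-F(\T'))^2]\le\E[(f-f')^2]
\le\frac{Ck}n\,\E\Big[\int_0^tA_u^4\,du\Big]+\frac{Ck^2}{n^2}\le n^{-\Delta+o(1)} .
\]
The theorem follows from \eqref{eq:rel} and Lemma~\ref{lem:var}.
\end{proof}

\section{Flips on the sphere}\label{sec:sphere}

In this section we prove Theorem~\ref{thm:sphere}. The map now has its own conformal
structure, which a flip changes locally. What we need is a moment bound for the size of
a face. We obtain it from the qualitative statement (E) by surrounding the flipped edge
with independent annuli. Peeling was first used to study the conformal structure of
random maps by Curien \cite{Cur15}.

\subsection{Embedding convergence and the test function}\label{sec:E}

Let $\Q_n$ be a uniform rooted quadrangulation with $n$ faces. Let $\mathsf M_n$ be the
uniform map with $n$ edges associated with it by Tutte's bijection. Replace each face
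of $\Q_n$ by four equilateral triangles around a new central vertex. These triangles
are the flags of $\mathsf M_n$, and they form a Riemann sphere. Let $\mu_n$ be its
normalized area measure. Uniformize the surface so that three independent samples from
$\mu_n$ go to $0,1,\infty$.

\begin{enumerate}
\item[(E)] There are a constant $c_*>0$ and a coupling with the unit-area
$\sqrt{8/3}$-quantum sphere, embedded in the same way, such that the following hold in
probability. The measures $\mu_n$ converge weakly to its area measure $\mu$. The
maximal spherical diameter of a face tends to $0$. If $D$ is its metric, then
$c_*n^{-1/4}d_{\mathsf M_n}(x,y)-D(x,y)\to0$ uniformly over vertices $x,y$ of
$\mathsf M_n$.
\end{enumerate}
Leh\'ericy \cite{Leh} proved that $d_{\mathsf M_n}-d_{\Q_n}=o(n^{1/4})$ in
probability, uniformly over these vertices. So we may use the graph distance of $\Q_n$
in (E).

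Fix a nonzero Lipschitz function $\psi\ge0$ supported in $[1,2]$. For a non-atomic
probability measure $m$ on the sphere, put
\[
F(m)=\int\psi(\log|\chi|)\,dm^{\otimes4}.
\]
This is M\"obius invariant, so $F(\Q_n):=F(\mu_n)$ is a function of the unrooted
quadrangulation.

\begin{lem}\label{lem:var2}
Under {\rm(E)}, $\liminf_{n\to\infty}\Var F(\Q_n)>0$.
\end{lem}

\begin{proof}
The function $F$ is weakly continuous on non-atomic measures, so $F(\mu_n)\to F(\mu)$.
Suppose $F(\mu)$ is a.s.\ constant. The law of $\mu$ is equivalent to that of the
normalized area measure of a Gaussian free field with three logarithmic singularities
\cite{AHS}. By the Cameron--Martin theorem, $F$ a.s.\ takes the same constant value at
the normalization of $e^g\mu$, for all $g$ in a countable dense set of smooth
functions. Since $\mu$ has full support, these measures are weakly dense. So $F$ is
constant.

However, $F$ is positive for the round measure. For the measure with density
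proportional to $|z|^{-2}$ on $\{1<|z|<x\}$, it tends to $0$ as $x\to\infty$, since
$\chi$ then concentrates near $\{0,1,\infty\}$. This is a contradiction.
\end{proof}

By invariance under re-rooting, we may assume that the flipped edge is the root edge.
Let $U$ be the closed union of the one or two faces incident to it. Choose any conformal
coordinate with $0\in U$ and $\infty\notin U$. Let $\delta=\max_U|z|$ and
$a(z)=\min(1,\delta/|z|)$. The flip changes neither the complement of $U$ nor the area
of $U$. By Lemma~\ref{lem:surgery},
\begin{equation}\label{eq:sphere-surgery}
|F(\Q_n)-F(\Q_n')|\le C\Big(\int a\,d\mu_n\Big)^2 .
\end{equation}

\subsection{Peeling estimates}

We use edge peeling, for which we refer to \cite{Budd,Cur23}. The number of rooted
quadrangulations with a general boundary of length $2l$ and $m$ inner faces is
\[
N_l(m)=3^m\frac{(2l)!}{l!(l-1)!}\,\frac{(2m+l-1)!}{m!\,(m+l+1)!}.
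\]
Let $c_l=2^l(2l)!/(l!(l-1)!)$. Then for all $l,m\ge1$,
\begin{equation}\label{eq:count}
N_l(m)\le Cc_l12^mm^{-5/2},\quad\text{and}\quad
N_l(m)\sim\frac{c_l}{2\sqrt\pi}12^mm^{-5/2}\ \text{ uniformly for }l^2=o(m).
\end{equation}
The Boltzmann law gives weight $12^{-m}$ to each such map. Its partition function is
\[
Z_l=\frac{2^{l+1}}{(l+1)(l+2)}\binom{2l}l,\qquad\text{so that}\quad Z_0=1,\quad
Z_l\le8Z_{l-1}.
\]

We explore the uniform infinite planar quadrangulation (UIPQ) as follows. First reveal
the faces incident to the root edge. Then always peel a uniformly chosen edge of the
hole, and fill in any finite hole which is cut off. The half-perimeter of the hole is a
Markov chain with the following properties \cite{Budd,Cur23}.
\begin{itemize}
\item It is a random walk with steps at most $1$, conditioned to stay positive by an
increasing harmonic function $h^\uparrow(l)\asymp\sqrt l$.
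\item A step cuts off a hole of half-perimeter $l$ with probability at most
$C(l+1)^{-5/2}$. This hole is filled by an independent Boltzmann quadrangulation.
\item The scaling limit of the chain is a $3/2$-stable process with no positive jumps,
conditioned to stay positive.
\end{itemize}
Run the exploration in continuous time, with each edge of the hole peeled at rate $1$.
It is then the growth of the filled ball about the root faces for first passage
percolation on the dual map, with i.i.d.\ standard exponential weights \cite{BC}. Write
$d_{\rm fpp}$ for this distance. Let $T_P$ be the number of steps, and $\tau_P$ the
time, until the half-perimeter first equals $P$. Let $V_P$ be the number of faces
explored by then.

\begin{lem}\label{lem:peel}
For $1<p<3/2$ we have $\E[V_P^p]\le C_pP^{2p}$. Moreover,
$\limsup_{P\to\infty}\P[\tau_P/\sqrt P\notin[1/x,x]]$ decays faster than any power of
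$x$ as $x\to\infty$.
\end{lem}

\begin{proof}
The chain increases by at most $1$ per step. So $T_P$ and $\tau_P$ become
stochastically smaller when it starts closer to $P$. By the Markov property, tightness
of $T_P/P^{3/2}$ or of $\tau_P/\sqrt P$ therefore implies uniform exponential tails.

The first variable is tight by the scaling limit. From $2l$, the chain stays above $l$
forever with probability $h^\uparrow(l)/h^\uparrow(2l)\ge c$. So it spends $O(l^{3/2})$
steps in $[1,l]$ in expectation. Summing over dyadic $l$ gives $\E[\tau_P]\le C\sqrt P$.
This proves the upper tail bound for $\tau_P$.

For the lower tail, note that $\tau_P$ dominates a sum of $T_P$ independent
exponentials of rate $2P$. The variable $T_P/P^{3/2}$ converges in law to a first
passage time of the conditioned stable process. This time has all negative moments.
Indeed, between levels $1/2$ and $1$ the conditioned process has bounded density with
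respect to the unconditioned one, whose upward passage times are one-sided stable.

By \eqref{eq:count}, a Boltzmann quadrangulation of half-perimeter $l$ has more than
$x$ faces with probability at most $C(l^2/x)^{3/2}$. So before $T_P$, the number of
faces added in one step has conditional mean at most $CP^{1/2}$, and conditional $p$th
moment at most $CP^{2p-3/2}$. Burkholder's inequality gives
\[
\E[V_P^p]\le CP^{p/2}\E[T_P^p]+CP^{2p-3/2}\E[T_P]\le CP^{2p}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:fpp}
With probability tending to $1$, all weights on the dual of $\Q_n$ are at most
$\log^2n$, and for all pairs of faces,
\[
C^{-1}d_{\Q_n}-\log^3n\le d_{\rm fpp}\le Cd_{\Q_n}+\log^3n .
\]
Here $d_{\Q_n}$ is the graph distance between the vertex sets of the two faces.
\end{lem}

\begin{proof}
The bound on the weights is a union bound. The dual has degree $4$. So a union bound
also shows that every simple dual path with $l$ edges has weight between
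$cl-\log^2n$ and $C(l+\log^2n)$. The dual distance is at least $d_{\Q_n}/2$. It is at
most the sum of the degrees along a geodesic of $\Q_n$. It thus suffices to show that
every simple path in $\Q_n$ with $l\ge1$ edges has total degree at most $Cl+\log^2n$.

Slitting along such a path gives a quadrangulation with a boundary of length $2l$.
Explore a Boltzmann quadrangulation with this boundary, always peeling next to a corner
of a hole located at a vertex of the original boundary. Since $Z_{j-1}/Z_j\ge1/8$ for
all $j$, the two edges at this corner are glued to each other with probability at least
$1/8$. This removes the corner, and no step increases the number of such corners. So
the number of edges incident to the boundary is dominated by a sum of $2l$ independent
geometric variables.

The total Boltzmann weight of quadrangulations with a marked path of length $l$ and
total degree at least $x$ is therefore at most $C^le^{-cx}$. Rooting and conditioning
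on $n$ faces cost a polynomial factor in $n$. Sum over $l$ to conclude.
\end{proof}

We explore $\Q_n$ in the same way as the UIPQ, except that when a hole splits we fill
in the part with fewer faces. A given explored map with $v$ faces and a hole of
half-perimeter $l$ is contained in $\Q_n$ with probability $N_l(n-v)/N_1(n)$. Its
probability in the UIPQ is the limit of this ratio as $n\to\infty$. So
\eqref{eq:count} has two consequences.
\begin{enumerate}[label=(C\arabic*)]
\item The probability in $\Q_n$ of any exploration history with $v\le3n/4$ is at most
$C$ times its probability in the UIPQ.
\item The ratio of these probabilities tends to $1$, uniformly for $v+l^2=o(n)$.
\end{enumerate}

\subsection{Moduli of the explored annuli}

Fix a large integer $K$. In the UIPQ, let $\Omega_j$ be the interior of the explored
surface when the half-perimeter first equals $K^j$, for $j\ge1$. It is an open disk.
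Later steps only glue its boundary edges, so it is conformally embedded in the final
surface. Let $M_j$ be the modulus of the annulus between $\partial\Omega_j$ and
$\partial\Omega_{j+1}$, with $M_j=0$ if these boundaries touch. Let $W_j$ be the number
of faces added between these two times, and let $W_0=V_K$.

The pair $(M_j,W_j)$ depends only on the map glued into the hole during this stage. By
the Markov property, these pairs are independent.

\begin{prop}\label{prop:modulus}
Assume {\rm(E)}. For each $\ep>0$ there is a $K$ such that
$\E[e^{-8\pi M_j}]\le K^{-3+\ep}$ for all large $j$.
\end{prop}

\begin{proof}
Let $\alpha>0$ be small, $P=K^j$ and $n=\lfloor\Lambda P^2\rfloor$. With $K$ fixed, we
let $j\to\infty$ and then $\Lambda\to\infty$. All $o(1)$ terms refer to this limit.

By (C2) and Lemma~\ref{lem:peel}, the explorations of the UIPQ and of $\Q_n$ can be
coupled to agree until the half-perimeter reaches $KP$, with probability $1-o(1)$. The
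explored region then has $\mu_n$-mass $o(1)$. If $K$ is large, Lemma~\ref{lem:peel}
also shows that, except with probability $K^{-3}$,
\[
\tau_P\le K^\alpha\sqrt P\quad\text{and}\quad\tau_{KP}\ge K^{1/2-\alpha}\sqrt P .
\]
Every edge of $\partial\Omega_j$ belongs to a face within $d_{\rm fpp}$-distance
$\tau_P$ of the root. Every edge of $\partial\Omega_{j+1}$ is still unpeeled at time
$\tau_{KP}$, so it belongs to a face at distance at least $\tau_{KP}-\log^2n$. Put
\[
x=CK^\alpha\Lambda^{-1/4},\qquad y=cK^{1/2-2\alpha}.
\]
By Lemma~\ref{lem:fpp}, in the metric $c_*n^{-1/4}d_{\Q_n}$, the set $\partial\Omega_j$
lies within distance $x/2$ of the root, while $\partial\Omega_{j+1}$ lies at distance
at least $2xy$.

Under (E), the root converges to a $\mu$-typical point of the quantum sphere. As
$\Lambda\to\infty$ we have $xy\to0$. Near such a point, the rescaled sphere can be
coupled to agree with a quantum cone with probability $1-o(1)$
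\cite[Proposition 4.13]{DMS}. Apply Lemma~\ref{lem:metric} to this cone, with $x$ as
the unit of distance. Except with probability $y^{-6}+o(1)$, we obtain the following,
in a conformal coordinate centered at the limit of the root. The set $\partial\Omega_j$
lies in $B_{r_1}$. The set $\partial\Omega_{j+1}$ avoids a connected neighborhood of
the root which contains a loop surrounding $B_{r_2}$.

The disk $B_{r_1}$ and the region enclosed by the loop have mass $o(1)$. So do
$\Omega_j$ and $\Omega_{j+1}$. It follows that $\Omega_j\subset B_{r_1}$. It also
follows that the complement of $\Omega_{j+1}$, which is connected, lies outside the
loop, so that $B_{r_2}\subset\Omega_{j+1}$. Hence $e^{-2\pi M_j}\le\min(1,r_1/r_2)$ on
these events, and
\[
\limsup_{j\to\infty}\E[e^{-8\pi M_j}]\le K^{-3}+2y^{-6+\alpha}.
\]
Choose $\alpha$ small and then $K$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sphere}}

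Fix $\ep\in(0,1)$, and take $K$ from Proposition~\ref{prop:modulus}. Put
\[
\Pi_j=\exp\Big(-2\pi\sum_{1\le i<j}M_i\Big).
\]
In the UIPQ, $\Pi_j$ is independent of $W_j$, and $\E[\Pi_j^4]\le CK^{-(3-\ep)j}$. Let
$p=(3-\ep)/2$. By Lemma~\ref{lem:peel},
\begin{equation}\label{eq:stage}
\E\big[\min(1,W_j/n)^4\,\Pi_j^4\big]\le n^{-p}\,\E[W_j^p]\,\E[\Pi_j^4]\le Cn^{-p},
\end{equation}
uniformly in $j\ge0$.

Now explore $\Q_n$ until more than $n/2$ faces have been revealed. We always fill in
the smaller part, so at most $3n/4$ faces have been revealed at that point, and (C1)
applies. Let $j_*$ be the index of the stage in progress. The half-perimeter is $O(n)$,
so $j_*\le C\log n$. Define $W_j$ and $\Pi_j$ for $j\le j_*$ as above, where $W_{j_*}$
counts only the faces added before we stop.

In \eqref{eq:sphere-surgery}, choose the coordinate so that $\infty$ is unexplored. A
point $z\notin\Omega_j$ and the point $\infty$ are separated from $U$ by the nested
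annuli with moduli $M_1,\dots,M_{j-1}$. Superadditivity of the modulus and
Teichm\"uller's bound \cite[Chapter 4]{Ahl} give $a(z)\le32\,\Pi_j$. This applies to
the faces added in stage $j$, and with $j=j_*$ to the unexplored faces. Moreover
$\Pi_j$ is decreasing in $j$, and $\sum_{j\le j_*}W_j>n/2$. Therefore
\[
\int a\,d\mu_n\le32\sum_{j\le j_*}\frac{W_j}n\,\Pi_j+32\,\Pi_{j_*}
\le96\sum_{j\le j_*}\min(1,W_j/n)\,\Pi_j .
\]
By (C1) and \eqref{eq:stage}, the fourth moment of the right side is at most
$C(\log n)^4n^{-p}$. So \eqref{eq:sphere-surgery} gives
\[
\E[(F(\Q_n)-F(\Q'_n))^2]\le C(\log n)^4\,n^{-(3-\ep)/2}.
\]
The theorem follows from \eqref{eq:rel} and Lemma~\ref{lem:var2}.\qed

\end{document}
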